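\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\R}{\mathcal{R}}

\title{\bf Long paths and circumference in a highly connected graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The {\bf circumference} $c(G)$ of a graph $G$ is the length of a longest cycle, and $p(G)$ denotes the length of a longest path. A conjecture of Bondy and Locke asserts that the infimum of $c(G)/p(G)$ over all $k$-connected graphs tends to $1$ as $k$ grows. Locke's lower bound of 1982 tends to $\frac23$. We prove the conjecture by showing that every $k$-connected graph satisfies $c(G)\ge (1-500k^{-1/7})\,p(G)$. More strongly, every path with $p\ge k$ edges has all but at most $500k^{-1/7}p$ of its edges on a single cycle.
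\end{abstract}

\section{Introduction}

A graph with a long cycle has a long path. How far the converse holds depends on the connectivity. Let $c(G)$ and $p(G)$ be the lengths of a longest cycle and a longest path in a graph $G$. Dirac \cite{Dir} proved that $c(G)\ge\sqrt{2p(G)}$ when $G$ is $2$-connected, and for such graphs the square root cannot be avoided. Bondy and Locke \cite{BonLoc} showed that $c(G)\ge\frac25p(G)$ when $G$ is $3$-connected. Our subject is the following conjecture, which goes back to their work \cite{BonLoc,Loc}.

\begin{conjecture}[Bondy and Locke]\label{con-BL}
There are constants $\gamma_k$, $k\ge3$, with $\lim_{k\to\infty}\gamma_k=1$, such that $c(G)\ge\gamma_k\,p(G)$ for every $k$-connected graph $G$.
\end{conjecture}

Locke \cite{Loc} proved that one can take $\gamma_k=\frac{2k-4}{3k-4}$. As far as we know, no general bound with a limit greater than $\frac23$ has been published. Recently, Ma, Ning and Zhao \cite{MaNinZha} extended the linear bound of Bondy and Locke to graphs satisfying a local $3$-connectivity condition. They used this extension to prove a linear lower bound in Smith's conjecture on the intersection of longest cycles.

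Our approach builds on work of McGuinness \cite{Mcg}, who showed that two highly linked skew circuits $C_1,C_2$ in a binary matroid have total size well below twice the circumference. He first uses Tutte's linking lemma to pass to a minor in which the linkage is carried by an independent set of single elements. He then uses Ramsey-type theorems to put the connecting circuits in order. In the main case, this produces \emph{disjoint} cycles, each of which turns $C_1\cup C_2$ into a single circuit by symmetric difference. We use the same three steps to join two cycles of a graph at a small cost. What we add is a way of replacing a path by a family of cycles which is thin enough for arbitrarily many such joins to be made together.

The following theorem settles Conjecture \ref{con-BL}.

\begin{theorem}\label{the-main}
Let $G$ be a $k$-connected graph, where $k\ge2$, and let $P$ be a path in $G$ with $p\ge k$ edges. Then some cycle of $G$ contains at least $(1-500k^{-1/7})\,p$ edges of $P$. In particular,
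$$c(G)\ge(1-500k^{-1/7})\,p(G).$$
\end{theorem}

Repeated application gives a version for several paths.

\begin{corollary}\label{cor-paths}
Let $G$ be a $k$-connected graph, where $k\ge2$. If $G$ contains $t$ disjoint paths having $n$ vertices in total, then $c(G)\ge(1-501tk^{-1/7})\,n$.
\end{corollary}

The error term in Theorem \ref{the-main} cannot be smaller than $\frac1{k+1}$. Indeed, the join of $K_k$ with $k+1$ large disjoint cliques of equal size is $k$-connected and has a Hamilton path, while every cycle misses one of these cliques. We have not tried to optimise the exponent $\frac17$, and we do not determine the true order of the error term.

\subsection{Notation}

Graphs are finite and simple unless we say otherwise, and {\bf disjoint} means vertex-disjoint. For subgraphs $F$ and $F'$, we write $F+F'$ for the subgraph formed by the edges lying in exactly one of them. For a vertex set $X$, we write $F[X]$ for the subgraph of $F$ induced by $X\cap V(F)$. An {\bf interval} is a set $[a,b]=\{a,a+1,\dots,b\}$ of integers, where $a\le b$.

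A {\bf layout} of a graph assigns an interval $J(v)$ to each vertex $v$ so that the intervals of adjacent vertices intersect. Thus the union of the intervals over a connected subgraph is again an interval. For an integer $t$ and an interval $I$, we put
$$V_t=\{v \mid t\in J(v)\}\qquad\text{and}\qquad U(I)=\{v\mid J(v)\subseteq I\}.$$

\section{An overview of the proof}

Until Section \ref{sec-complete}, we fix an integer $r\ge4$ and put
$$s=2r+7,\quad d=10s,\quad N=512d^4,\quad K=8dN,\quad k_0=d^2K=2^{12}d^7.$$
Let $G$ be a graph with a layout. We call a subgraph $F$ of $G$ a {\bf thin system} if it satisfies the following conditions.

\begin{itemize}
\item[{\bf F1})] $F$ is the union of one or more disjoint cycles, each of length at least $K$.
\item[{\bf F2})] For all $t$, the graph $F[V_t]$ has at most $s$ components.
\item[{\bf F3})] For all $t$, at most $s$ vertices of $F$ lie in $V_t\cap V_{t+3}$.
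\item[{\bf F4})] For all $t$, the graph $G-V(F)$ has at most $sK$ pairwise disjoint connected subgraphs which meet both $V_t$ and $V_{t+3}$.
\end{itemize}

There is no bound on the number of cycles in $F$ or on the sizes of the sets $V_t$. Theorem \ref{the-main} will follow from two lemmas.

\begin{lemma}\label{lem-system}
Let $G$ be $k_0$-connected and let $P$ be a path in $G$ with $p\ge k_0$ edges. Then $G$ has a layout and a thin system containing all but at most $\frac{2p}r+\frac{5p}{d^2}$ edges of $P$.
\end{lemma}

\begin{lemma}\label{lem-merge}
Let $G$ be a $k_0$-connected graph with a layout and a thin system $F$, and let $E_0\subseteq E(F)$. Then some cycle of $G$ contains all but at most $|E_0|/d$ edges of $E_0$.
\end{lemma}

We prove Lemma \ref{lem-system} in Section \ref{sec-flow}. We regard $P$ as a flow of value one between its ends. Augmenting this flow once turns $P$ into a union of disjoint cycles; the vines used in \cite{Dir,BonLoc,Loc} are augmentations of this kind which give just one cycle. We take $r$ simultaneous augmenting paths which return to $P$ as few times as possible. One of them removes few edges of $P$, and the dual solution of this minimisation problem supplies the layout.

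The proof of Lemma \ref{lem-merge} occupies Sections \ref{sec-minor} to \ref{sec-exchange}. We pass to a minor in which all connections between the cycles of $F$ have length one or two. We then fix an order in which to join the cycles, and reserve $N$ disjoint connections for each join. These lie in $U(I)$ for an interval $I$, and no integer belongs to more than $d$ of the intervals used. Finally, the Erd\H{o}s--Szekeres theorem gives many disjoint ways of making each join. We choose one which does little damage to $E_0$ and to the connections reserved for later joins.

\section{Replacing the path by cycles}\label{sec-flow}

In this section $G$ is $k_0$-connected and $P=v_0v_1\cdots v_p$, where $p\ge k_0$. Let $x=v_0$ and $y=v_p$.

\subsection{The network $D$}

The network $D$ has two nodes $v^-$ and $v^+$ for each vertex $v$ of $G$. Its arcs are of four types:

\begin{itemize}
\item[1)] $u^-u^+$, of capacity $1$, for each $u\notin V(P)$;
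\item[2)] $v^+v^-$, of infinite capacity, for each $v\in V(P)$;
\item[3)] $v_i^-v_{i-1}^+$, of capacity $1$, for each $i\in[1,p]$;
\item[4)] $u^+v^-$, of infinite capacity, for each ordered pair $(u,v)$ of adjacent vertices.
\end{itemize}

An arc $u^+v^-$ of type 4 has cost $1$ if $v\in V(P)$. All other arcs have cost $0$. The arcs of types 2 and 3 form a directed path $W$ from $y^+$ to $x^-$. Note that $v_i^-v_{i-1}^+$ is the only arc leaving $v_i^-$ and the only arc entering $v_{i-1}^+$. No arc leaves $x^-$ and no arc enters $y^+$. All flows below go from $x^+$ to $y^-$.

\begin{observation}\label{obs-flow}
$D$ has a flow of value $r$ and cost at most $2rp/(k_0-1)$.
\end{observation}

\begin{proof}
Consider the digraph with an arc $v^-v^+$ for every vertex $v$, together with the arcs of type 4. Each path from $x$ to $y$ in $G$ gives a unit flow in this digraph. By Menger's theorem, $G$ has $k_0$ internally disjoint such paths. Add their flows and subtract the flow given by $P$. The result takes values in $\{-1,0,1\}$. It is negative only on arcs used by $P$, and it is not positive on $v^-v^+$ for any $v\in V(P)$. Reversing the negative arcs therefore gives an integral flow of value $k_0-1$ in $D$.

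This flow contains $k_0-1$ directed paths from $x^+$ to $y^-$, no two of which share an arc of type 1 or 3. On each path, every arc of cost $1$ other than the last arc is followed by an arc of type 3. So the paths have total cost at most $p+k_0-1\le2p$. The $r$ cheapest of them give the required flow.
\end{proof}

We shall use the standard optimality conditions for minimum cost flows (see \cite[Chapters 3 and 9]{AhuMagOrl}).

\begin{theorem}\label{the-flow}
Suppose that a network with integral or infinite capacities and nonnegative integral costs has a flow of value $r$. Then it has a cheapest flow of value $r$ which is the sum of $r$ directed paths from the source to the sink. Moreover, there is an integer-valued function $\pi$ on the nodes such that, for every arc $\alpha\beta$,
\begin{itemize}
\item[{\bf P1})] if the flow on $\alpha\beta$ is less than its capacity, then $\pi(\beta)-\pi(\alpha)\le\mathrm{cost}(\alpha\beta)$;
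\item[{\bf P2})] if the flow on $\alpha\beta$ is positive, then $\pi(\beta)-\pi(\alpha)\ge\mathrm{cost}(\alpha\beta)$.
\end{itemize}
\end{theorem}

Fix such paths $Q_1,\dots,Q_r$ and such a function $\pi$ for $D$. By P2), $\pi$ is nondecreasing along each $Q_i$. We may assume that
\begin{equation}\label{eq-order}
\pi(v^-)\le\pi(v^+)\quad\text{for all }v\in V(G).
\end{equation}
For $v\in V(P)$ this follows from P1). If it fails for some $v\notin V(P)$, then no flow passes through $v^-$, and lowering $\pi(v^-)$ to $\pi(v^+)$ preserves P1) and P2).

For an integer $j$, an arc $\alpha\beta$ {\bf rises across} $j$ if $\pi(\alpha)\le j<\pi(\beta)$. It {\bf falls across} $j$ if $\pi(\beta)\le j<\pi(\alpha)$.

\begin{observation}\label{obs-rise}
For all $j$, at most $r$ arcs of types 1, 2 and 3 rise across $j$, and at most $r+1$ arcs of $W$ fall across $j$.
\end{observation}

\begin{proof}
By P1), such an arc can rise only if it is saturated, and so only if it lies on some $Q_i$. Each $Q_i$ has at most one arc rising across $j$. The second assertion holds because rises and falls across $j$ alternate along $W$.
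\end{proof}

\subsection{The layout}

Using (\ref{eq-order}), we define
$$J(v)=\begin{cases}[\pi(v^-)-1,\ \pi(v^+)]&\text{if }v\in V(P),\\ [\pi(v^-),\ \pi(v^+)]&\text{otherwise.}\end{cases}$$
If $u$ and $v$ are adjacent, then P1) for the arc $u^+v^-$ says that $\min J(v)\le\max J(u)$. The same holds with $u$ and $v$ exchanged. Hence $J$ is a layout of $G$.

\begin{observation}\label{obs-layout}
For all $t$:
\begin{itemize}
\item[i)] at most $r$ vertices outside $P$ lie in $V_t\cap V_{t+1}$;
\item[ii)] at most $2r+1$ vertices lie in $V_t\cap V_{t+3}$;
\item[iii)] $P[V_t]$ has at most $2r+2$ components.
\end{itemize}
\end{observation}

\begin{proof}
For a vertex as in i), its arc of type 1 rises across $t$. For a vertex as in ii), either its arc of type 1 rises across $t+1$, or its arc of type 2 falls across $t+1$. So i) and ii) follow from Observation \ref{obs-rise}.

A vertex $v$ of $P$ lies in $V_t$ if and only if $\pi(v^+)\ge t$ and $\pi(v^-)\le t+1$. At most $2r+1$ arcs of $W$ rise or fall across any given integer. Hence the truth value of each of these two inequalities changes at most $2r+1$ times as $v$ moves along $P$. Thus at most $4r+2$ edges of $P$ have exactly one end in $V_t$, and iii) follows.
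\end{proof}

\subsection{The cycles given by one augmentation}

The paths $Q_i$ contain at most $p$ arcs of type 3 in total, and their total cost is at most $2rp/(k_0-1)$. For each of these two quantities, fewer than half of the paths exceed twice the average. So one of the paths, say $Q$, has at most $2p/r$ arcs of type 3 and has cost at most $4p/(k_0-1)$.

The path $Q$ consists alternately of jumps and runs, beginning and ending with a jump. A {\bf jump} starts at a node $u^+$ with $u\in V(P)$, passes only through nodes of vertices outside $P$, and ends with an arc of cost $1$. A {\bf run} is a subpath of $W$ from some $v_b^-$ to some $v_a^+$, where $a<b$. It corresponds to the subpath $v_a\cdots v_b$ of $P$, and we call the inner vertices of this subpath {\bf lost}. The {\bf range} of the run is $[\pi(v_b^-),\pi(v_a^+)]$. By P2), $\pi$ strictly increases along the last arc of every jump. Hence distinct runs have disjoint ranges.

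Let $F_0$ be obtained from $P$ by deleting the edges and inner vertices of the subpaths corresponding to runs, and then adding the walks in $G$ corresponding to jumps. If an edge now occurs twice, we keep both copies and regard them as a cycle of length $2$.

\begin{observation}\label{obs-F0}
$F_0$ is a union of at most $4p/(k_0-1)$ disjoint cycles, and it contains all but at most $2p/r$ edges of $P$. For all $t$, the graph $F_0[V_t]$ has at most $2r+5$ components.
\end{observation}

\begin{proof}
Let $v_i$ be an inner vertex of $P$ which is not lost. The edge $v_{i-1}v_i$ is deleted exactly when $v_i^-\in Q$, that is, when a jump ends at $v_i$. The edge $v_iv_{i+1}$ is deleted exactly when $v_i^+\in Q$, that is, when a jump starts at $v_i$. Each of $x$ and $y$ keeps its edge of $P$ and gains one edge. Each vertex of $F_0$ outside $P$ is passed once by one jump. Thus all degrees in $F_0$ equal $2$. Every cycle of $F_0$ contains the walk of some jump, and the number of jumps is the cost of $Q$. The deleted edges correspond to the arcs of type 3 in $Q$. This proves the first assertion.

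Deleting the subpath of a run increases the number of components of $P[V_t]$ by at most one, and does so only if the subpath contains an edge $v_{i-1}v_i$ of $P[V_t]$. In that case $\pi(v_i^-)\le t+1$ and $\pi(v_{i-1}^+)\ge t$, so the range of the run contains $t$ or $t+1$. There are at most two such runs.

Next, let $u,u'\in V_t\setminus V(P)$ be vertices visited by $Q$ in this order. Then $\pi(u^+)\ge t\ge\pi(u'^-)$, so $\pi$ equals $t$ on the part of $Q$ from $u^+$ to $u'^-$. This part has no arc of cost $1$. Therefore it lies within one jump, and all its vertices belong to $V_t$. So the jumps add at most one component. The bound now follows from Observation \ref{obs-layout} iii).
\end{proof}

\subsection{Blocking the lost vertices}

If $v$ is lost, then $Q$ uses the arc $v^+v^-$. By P2) and (\ref{eq-order}), $\pi(v^-)=\pi(v^+)$. Let $L_j$ be the set of lost vertices for which this common value is $j$, so that $J(v)=[j-1,j]$ for $v\in L_j$. The set $L_j$ comes from a single run, and $\pi$ is monotone along that run. Hence $L_j$, if nonempty, is the vertex set of a subpath of $P$, and we identify it with this subpath.

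Let $Y_j$ be the set of vertices $v\notin V(P)\cup V(F_0)$ with $J(v)=\{j\}$. A {\bf $j$-path} is a path from $L_j$ to $L_{j+1}$ whose inner vertices all lie in $Y_j$. To obtain F4), we must deal with these paths.

\begin{lemma}\label{lem-block}
For all $j$, either a set of at most one vertex meets every $j$-path, or there is a cycle $B_j$ which meets every $j$-path and consists of two $j$-paths, a subpath of $L_j$ and a subpath of $L_{j+1}$.
\end{lemma}

\begin{proof}
If the first outcome fails, then by Menger's theorem there are two disjoint $j$-paths. Choose them so that their ends on $L_j$ are as far apart on $L_j$ as possible, and let $B_j$ be the cycle which they form with subpaths of $L_j$ and $L_{j+1}$. A $j$-path disjoint from $B_j$ would have its end on $L_j$ outside the subpath used. Together with one of the two chosen paths, it would contradict our choice.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-system}]
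Let $F_1$ be the union of $F_0$ and the cycles $B_j$ for those even $j$ where the first outcome of Lemma \ref{lem-block} fails. All of these cycles are disjoint. The set $V_t$ can meet $B_j$ only if $|j-t|\le1$, and then $B_j[V_t]$ is connected. By Observation \ref{obs-F0}, $F_1[V_t]$ has at most $2r+7=s$ components.

Call a cycle of $F_1$ {\bf short} if its length is less than $K$, and let $F$ be the union of the other cycles of $F_1$. The short cycles of $F_0$ have at most $4Kp/(k_0-1)\le5p/d^2$ edges in total. So $F$ contains the required number of edges of $P$, and in particular it is nonempty. Conditions F1) and F2) are now clear, and F3) follows from Observation \ref{obs-layout} ii).

To prove F4), fix $t$ and let $j$ be the even member of $\{t+1,t+2\}$. Let $S$ consist of
\begin{itemize}
\item the vertices of the short cycles which meet $V_j$;
\item the vertices outside $P$ which lie in $V_{j-1}\cap V_j$ or in $V_j\cap V_{j+1}$;
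\item a set of at most one vertex meeting every $j$-path, if there is such a set.
\end{itemize}
By Observation \ref{obs-layout} i), $|S|\le s(K-1)+2r+1\le sK$. It is enough to show that $S$ meets every connected subgraph of $G-V(F)$ which meets both $V_t$ and $V_{t+3}$.

In such a subgraph, take a shortest path $R=u_0\cdots u_h$ with $\min J(u_0)<j$ and $\max J(u_h)>j$. By minimality, each inner vertex of $R$ has the interval $\{j\}$. Since adjacent vertices have intersecting intervals, we also have $u_0\in V_{j-1}\cap V_j$ and $u_h\in V_j\cap V_{j+1}$.

Suppose that $R$ avoids $S$. Since $V(R)\subseteq V_j$, it avoids all short cycles, and hence it avoids $F_1$. Its ends lie on $P$, so they are lost, which gives $u_0\in L_j$ and $u_h\in L_{j+1}$. Its inner vertices lie outside $P$, because the interval of a vertex of $P$ has at least two elements. Thus $R$ is a $j$-path avoiding both $S$ and $F_1$, contrary to Lemma \ref{lem-block}.
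\end{proof}

\section{Reducing the problem to a minor $H$}\label{sec-minor}

We now begin the proof of Lemma \ref{lem-merge}. Let $G$, $F$ and $E_0$ be as in that lemma. We may assume that $F$ has $n\ge2$ cycles. For a set $\A$ of cycles of $F$, let $V(\A)$ be the union of their vertex sets. A vertex outside $F$ is {\bf free}. We shall delete and contract edges whose ends are both free, discarding loops and repeated edges. In any graph so obtained, the {\bf weight} of a vertex set $X$ is
$$\omega(X)=|X\setminus V(F)|+d^2\,|X\cap V(F)|.$$

A {\bf separation} is a pair $(S,T)$ of vertex sets covering the graph, with no edge between $S\setminus T$ and $T\setminus S$. Its {\bf order} is $\omega(S\cap T)$. It {\bf splits} $F$ if the cycles of $F$ can be partitioned into nonempty sets $\A$ and $\B$ with $V(\A)\subseteq S$ and $V(\B)\subseteq T$. We call a graph {\bf good} if every separation which splits $F$ has order at least $k_0$.

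The graph $G$ is good. To see this, let $(S,T)$ split $F$. If $S\cap T$ contains the vertex set of a cycle of $F$, then its weight is at least $d^2K=k_0$. Otherwise $S\setminus T$ and $T\setminus S$ are both nonempty, so $|S\cap T|\ge k_0$.

The next lemma plays the role that Tutte's linking lemma \cite{Tut} plays in \cite{Mcg}. It is a weighted form of the reduction step of Hind and Oellermann \cite{HinOel} (see also \cite{CheKor}), and we include a proof.

\begin{lemma}\label{lem-reduce}
If $G'$ is good and $e=uv$ is an edge joining two free vertices, then $G'-e$ or $G'/e$ is good.
\end{lemma}

\begin{proof}
Suppose that neither is good. Then $G'-e$ has a separation $(S_1,T_1)$ of order at most $k_0-1$ which splits $F$. So does $G'/e$, and there the new vertex must lie on both sides, since $G'$ is good. Undoing the contraction gives a separation $(S_2,T_2)$ of $G'$ which splits $F$, has order at most $k_0$, and satisfies $u,v\in S_2\cap T_2$.

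Let $(\A_1,\B_1)$ and $(\A_2,\B_2)$ be the associated partitions of the cycles. All four parts are nonempty. So, after exchanging $S_2$ with $T_2$ and $\A_2$ with $\B_2$ if necessary, both $\A_1\cap\A_2$ and $\B_1\cap\B_2$ are nonempty. The pairs
$$(S_1\cap S_2,\ T_1\cup T_2)\qquad\text{and}\qquad(S_1\cup S_2,\ T_1\cap T_2)$$
are then separations of $G'-e$ which split $F$. Each has a side containing both $u$ and $v$, so both are separations of $G'$. The sum of their orders equals the sum of the orders of $(S_1,T_1)$ and $(S_2,T_2)$, which is at most $2k_0-1$. This is impossible, since $G'$ is good.
\end{proof}

Applying the lemma repeatedly, we obtain a good graph $H$ in which no two free vertices are adjacent. The free vertices of $H$ represent pairwise disjoint connected subgraphs of $G-V(F)$. Every cycle of $H$ therefore lifts to a cycle of $G$ which retains its edges from $F$, so it is enough to find the required cycle in $H$.

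Give each free vertex of $H$ the union of the intervals of the vertices which it represents. This defines a layout of $H$, and from now on $V_t$ and $U(I)$ refer to this layout. Conditions F2) and F3) are unaffected. By F4), at most $sK$ free vertices of $H$ lie in $V_t\cap V_{t+3}$, for each $t$.

A {\bf link} is a path in $H$ whose ends lie on different cycles of $F$ and whose inner vertices are free. A link has at most one inner vertex.

\begin{observation}\label{obs-links}
Let $\B$ be a nonempty proper subset of the cycles of $F$. If $X$ meets every link with exactly one end in $V(\B)$, then $\omega(X)\ge k_0$.
\end{observation}

\begin{proof}
Every path from $V(\B)$ to $V(F)\setminus V(\B)$ contains such a link, and so meets $X$. Hence $X=S\cap T$ for a separation $(S,T)$ which splits $F$.
\end{proof}

\section{Choosing the order of the joins}\label{sec-order}

\subsection{Groups and their spans}

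A {\bf group} is a nonempty set $\A$ of cycles of $F$. Let $[a,b]$ be the smallest interval containing $J(v)$ for all $v\in V(\A)$. The {\bf span} of $\A$ is $\sigma(\A)=[a-4,b+4]$. If two spans intersect, then the span of the union of the two groups is the union of their spans.

Let $X(\A)$ consist of the free vertices whose interval contains $[a-3,a]$ or $[b,b+3]$, together with the vertices of $F$ whose interval contains $[a-5,a-2]$ or $[b+2,b+5]$. This set has at most $2sK$ free vertices and at most $2s$ vertices of $F$.

\begin{observation}\label{obs-span}
If a link has an end in $V(\A)$ and avoids $X(\A)$, then all its vertices lie in $U(\sigma(\A))$.
\end{observation}

\begin{proof}
The end in $V(\A)$ has its interval inside $[a,b]$. The interval of an inner vertex meets $[a,b]$, and hence lies inside $[a-2,b+2]$. In either case the interval of the other end meets $[a-2,b+2]$, and hence lies inside $[a-4,b+4]$.
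\end{proof}

\subsection{The intervals $I_i$ and the families $\R_i$}

We start with the partition of the cycles of $F$ into $n$ groups of size one. In each of $n-1$ {\bf steps}, we shall replace two groups of the current partition by their union.

\begin{lemma}\label{lem-order}
The steps can be chosen, together with intervals $I_1,\dots,I_{n-1}$ and families $\R_1,\dots,\R_{n-1}$, so that the following hold.
\begin{itemize}
\item[i)] If step $i$ joins $\A$ and $\B$, then $\R_i$ consists of $N$ disjoint links between $V(\A)$ and $V(\B)$, all of whose vertices lie in $U(I_i)$.
\item[ii)] Every integer belongs to at most $d$ of the intervals $I_i$.
\item[iii)] $\max I_1\le\max I_2\le\dots\le\max I_{n-1}$.
\end{itemize}
\end{lemma}

\begin{proof}
We shall only join groups whose spans intersect, and $I_i$ will be the intersection of the two spans. For an integer $t$, consider the number of current groups whose span contains $t$. At the start, each such group is a cycle meeting one of $V_{t-4},\dots,V_{t+4}$, so by F2) the number is at most $9s\le d$. At step $i$ it drops by one if $t\in I_i$, and is unchanged otherwise. This will give ii).

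At step $i$, let $\B$ be a current group for which $\max\sigma(\B)$ is least. Call another current group $\A$ a {\bf neighbour} if $\sigma(\A)$ meets $\sigma(\B)$. The span of every neighbour contains $\max\sigma(\B)$, so there are at most $d-1$ neighbours. For each neighbour $\A$, take a maximal family $\R(\A)$ of disjoint links between $V(\A)$ and $V(\B)$ with all vertices in $U(\sigma(\A)\cap\sigma(\B))$.

We claim that one of these families has at least $N$ members. Suppose not. Let $X$ be the union of $X(\B)$, the sets $X(\A)$ for all neighbours $\A$, and the vertex sets of all links in the families $\R(\A)$. Then
$$\omega(X)\le d\,(2sK+N)+d^3(2s+2N)\le\frac{k_0}5+\frac K8+\frac{k_0}2<k_0.$$
By Observation \ref{obs-links}, some link $R$ with exactly one end in $V(\B)$ avoids $X$. By Observation \ref{obs-span}, $V(R)\subseteq U(\sigma(\B))$. So the other end of $R$ belongs to $V(\A)$ for a neighbour $\A$. The same observation now gives $V(R)\subseteq U(\sigma(\A))$. This contradicts the maximality of $\R(\A)$, and proves the claim.

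Join $\B$ to a neighbour $\A$ with $|\R(\A)|\ge N$, and let $\R_i$ consist of $N$ members of $\R(\A)$. Then i) holds. We have $\max I_i=\max\sigma(\B)$, and a step cannot decrease the least right end of a span. So iii) holds as well.
\end{proof}

Links from different families may intersect. The following limits the interaction between steps.

\begin{observation}\label{obs-overlap}
Every vertex lies in $U(I_i)$ for at most $d$ values of $i$. For every $i$, there are at most $d$ values $j>i$ for which $U(I_i)\cap U(I_j)\ne\emptyset$.
\end{observation}

\begin{proof}
The first assertion follows from Lemma \ref{lem-order} ii). If $j>i$ and $U(I_i)$ meets $U(I_j)$, then $I_j$ meets $I_i$, and so contains $\max I_i$ by iii). The second assertion now also follows from ii).
\end{proof}

\section{The Erd\H{o}s--Szekeres theorem and disjoint exchanges}\label{sec-exchange}

The Ramsey-type result that we need is the theorem of Erd\H{o}s and Szekeres \cite{ErdSze}: every sequence of $m^2$ distinct numbers has a monotone subsequence of length $m$.

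Let $C_1$ and $C_2$ be disjoint cycles. A {\bf connector} is a path from $C_1$ to $C_2$ with no inner vertex on either cycle. An {\bf exchange} is a cycle $\Gamma$ made up of two disjoint connectors, a subpath of $C_1$ and a subpath of $C_2$. For any exchange $\Gamma$, the graph $C_1+C_2+\Gamma$ is a single cycle. The next lemma is the graphic counterpart of the construction of disjoint cycles in \cite{Mcg}; similar orderings of paths between two cycles are used in \cite{CheFauGou}.

\begin{lemma}\label{lem-exchange}
Given $4m^2$ disjoint connectors between $C_1$ and $C_2$, there are $m$ disjoint exchanges, each using two of these connectors.
\end{lemma}

\begin{proof}
Delete one edge from each cycle, and order the vertices along the two resulting paths. There are connectors $R_1,\dots,R_{2m}$ whose ends increase along the first path and are monotone along the second. For each $h\in[1,m]$, take $R_{2h-1}$, $R_{2h}$, and the subpaths of the two paths between their ends.
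\end{proof}

\subsection{The cycles $\Gamma_i$}

Let $m_i$ be the number of edges of $E_0$ with both ends in $U(I_i)$. Let $V(\R_j)$ be the set of vertices on the links of $\R_j$, and put $n_{ij}=|V(\R_j)\cap U(I_i)|$. Since $|V(\R_j)|\le3N$, Observation \ref{obs-overlap} gives
\begin{equation}\label{eq-sums}
\sum_im_i\le d\,|E_0|\qquad\text{and}\qquad\sum_in_{ij}\le3dN\quad\text{for all }j.
\end{equation}

\begin{lemma}\label{lem-gamma}
There are cycles $\Gamma_1,\dots,\Gamma_{n-1}$ in $H$ such that, with $F^0=F$ and $F^i=F^{i-1}+\Gamma_i$, the following hold for all $i\in[1,n-1]$.
\begin{itemize}
\item[{\bf G1})] $V(\Gamma_i)\subseteq U(I_i)$.
\item[{\bf G2})] $\Gamma_i$ contains at most $m_i/d^2$ edges of $E_0$.
\item[{\bf G3})] For all $j>i$, the cycle $\Gamma_i$ contains at most $n_{ij}/(6d)$ vertices of $V(\R_j)$.
\item[{\bf G4})] $F^i$ is a union of disjoint cycles, one for each group present after step $i$. The cycle of a group $\A$ contains every vertex of $V(\A)$ which lies on none of $\Gamma_1,\dots,\Gamma_i$.
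\item[{\bf G5})] For all $t$, the graph $F^i[V_t]$ has at most $s+4\,|\{h\le i\mid t\in I_h\}|$ components.
\end{itemize}
\end{lemma}

\begin{proof}
Conditions G4) and G5) hold for $i=0$. Suppose that $\Gamma_1,\dots,\Gamma_{i-1}$ have been chosen. Let $C_1$ and $C_2$ be the cycles of $F^{i-1}$ belonging to the two groups joined at step $i$.

Call a link of $\R_i$ {\bf intact} if it avoids $\Gamma_1,\dots,\Gamma_{i-1}$. By G3) and (\ref{eq-sums}), at most $3dN/(6d)=N/2$ links of $\R_i$ are not intact. By G4), an intact link has one end on $C_1$ and the other on $C_2$. Its inner vertex, if it has one, lies neither on $F$ nor on an earlier $\Gamma_h$, and so is not in $F^{i-1}$. Since $N/2=4(8d^2)^2$, Lemma \ref{lem-exchange} gives $8d^2$ disjoint exchanges for $C_1$ and $C_2$ which use intact links. We count those which fail G1), G2) or G3).

Let $I_i=[a,b]$ and suppose that an exchange $\Gamma$ fails G1). Its two links lie in $U(I_i)$. So one of its subpaths of $C_1$ or $C_2$, say $Z$, has both ends in $U(I_i)$ and an inner vertex outside $U(I_i)$. Let $w$ be the first such vertex on $Z$. It is adjacent to a vertex of $U(I_i)$, so $J(w)$ meets $I_i$ without being contained in it. Thus $w\in V_t$ for some $t\in\{a-1,b+1\}$. As $V_t$ is disjoint from $U(I_i)$, the component of $F^{i-1}[V_t]$ containing $w$ avoids the ends of $Z$, and hence is contained in $Z$. The exchanges are disjoint, so different exchanges give different components. By G5) and Lemma \ref{lem-order} ii), at most $2(s+4d)\le d^2$ exchanges fail G1).

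Now consider the exchanges satisfying G1). Since they are disjoint subgraphs of $H[U(I_i)]$, fewer than $d^2$ of them fail G2). For the same reason, fewer than $6d$ of them fail G3) for any given $j$, and none does so if $n_{ij}=0$. By Observation \ref{obs-overlap}, there are at most $d$ values $j>i$ with $n_{ij}>0$.

Altogether, fewer than $d^2+d^2+6d^2$ exchanges are excluded. Let $\Gamma_i$ be one of the others. Then $C_1+C_2+\Gamma_i$ is a cycle, it is disjoint from the other cycles of $F^{i-1}$, and it contains every vertex of $C_1\cup C_2$ outside $\Gamma_i$. This gives G4).

It remains to check G5). If $t\notin I_i$, then $\Gamma_i$ avoids $V_t$ by G1), so $F^i[V_t]=F^{i-1}[V_t]$. In general, $F^i$ arises from $F^{i-1}$ by deleting the edges and inner vertices of two subpaths and adding two links. Each of these four operations increases the number of components induced by $V_t$ by at most one. So G5) holds.
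\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-merge}]
Only one group remains after the last step, so $F^{n-1}$ is a cycle of $H$ by G4). It contains every edge of $E_0$ which lies on no $\Gamma_i$. By G2) and (\ref{eq-sums}), it misses at most $\sum_im_i/d^2\le|E_0|/d$ edges of $E_0$. Lifting it to $G$ gives the required cycle.
\end{proof}

\section{Completing the proof of Theorem \ref{the-main}}\label{sec-complete}

Let $G$, $k$ and $P$ be as in Theorem \ref{the-main}. If $k^{1/7}\le500$, then any cycle of $G$ will do. Otherwise, let $r=\lfloor k^{1/7}/125\rfloor$, so that $r\ge4$. Then $d=20r+70\le\frac{75}2r$. Since $2^{12}\le(\frac{10}3)^7$, we have
$$k_0=2^{12}d^7\le(125r)^7\le k.$$
Thus $G$ is $k_0$-connected and $p\ge k_0$. Let $F$ be the thin system given by Lemma \ref{lem-system}, and apply Lemma \ref{lem-merge} with $E_0=E(P)\cap E(F)$. The number of edges of $P$ missed by the resulting cycle is at most
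$$\frac{2p}r+\frac{5p}{d^2}+\frac pd\le\frac{3p}r\le500k^{-1/7}p,$$
where the last inequality uses $r\ge\frac45\cdot k^{1/7}/125$. Finally, $G$ has minimum degree at least $k$, so $p(G)\ge k$ and we may take $P$ to be a longest path. This proves Theorem \ref{the-main}, and with it Conjecture \ref{con-BL}. \qed

\begin{proof}[Proof of Corollary \ref{cor-paths}]
We may assume that $n\ge3$ and $501k^{-1/7}<1$. By adding at most $t$ new edges, we can join the given paths into a cycle of length $n$. Adding these edges one at a time gives $k$-connected graphs $G=G_0,G_1,\dots,G_u$, where $u\le t$ and $c(G_u)\ge n$. Since $c(G_{i+1})\ge k+1$, we have
$$p(G_i)\ge c(G_{i+1})-1\ge(1-\tfrac1k)\,c(G_{i+1}).$$
Theorem \ref{the-main} now gives $c(G_i)\ge(1-501k^{-1/7})\,c(G_{i+1})$. Hence $c(G)\ge(1-501k^{-1/7})^t\,n\ge(1-501tk^{-1/7})\,n$.
\end{proof}

\end{document}
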